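\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\dd}{\,\textup{d}}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}

\title{Irrationality of at least three of the\\ eleven numbers
$\zeta(5),\zeta(7),\ldots,\zeta(25)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Rivoal [Ri] proved that one of the nine numbers
$\zeta(5),\zeta(7),\ldots,\zeta(21)$ is irrational, and Zudilin [Zu1] shortened
the list to four. Lai and Zhou [LZ] found two irrational numbers among
$\zeta(5),\zeta(7),\ldots,\zeta(35)$. In 2026, using Hankel determinants,
Fauzan [Fa] proved that $\zeta(5)$ is irrational. Davidson [Da] then showed that
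each of the lists $\zeta(7),\ldots,\zeta(13)$ and $\zeta(15),\ldots,\zeta(41)$ of
odd zeta values contains an irrational number. Thus $\zeta(j)\notin\Q$ for three
odd integers $j$ with $5\le j\le 41$, and this is the best such bound known to
us. We replace $41$ by $25$:

\begin{theo}
There are at least three odd integers $j$ such that $5\le j\le 25$ and
$\zeta(j)\notin\Q$.
\end{theo}

In particular, two of $\zeta(7),\zeta(9),\ldots,\zeta(25)$ are irrational. Other
choices of the parameters strengthen the results of [Da] and [Ri] in their
original ranges:

\begin{theo}
i) There are at least four odd integers $j$ such that $5\le j\le 41$ and
$\zeta(j)\notin\Q$.

ii) No number field of degree $\le 2$ contains all of
$\zeta(5),\zeta(7),\ldots,\zeta(21)$.
\end{theo}

We also obtain a short new proof of Fauzan's theorem. We have not been able to
bring the bound in Theorem 1 down to $21$, nor to prove that $\zeta(7)$ is
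irrational.

Our determinants are built from the series
$$
S_n(R)=\sum_{d\in\cD}\chi_d
\sum_{\substack{a>d\,T_d\,n\\ \gcd(a,d)=1}}R\Big(\frac ad\Big),
$$
where $\cD$ is a small set of denominators, the $\chi_d$ are integers, the $T_d$
are positive constants, and $R$ is an odd rational function with poles at
$\pm1,\ldots,\pm n$. The use of several denominators to eliminate prescribed zeta
values is due to Zudilin [Zu2] and Sprang [Sp]. It was developed in [FSZ], [LY]
and [LZ], and combined with Hankel determinants in [FLSZ].

In those papers $R$ is made to vanish at the fractions $a/d$ lying between its
poles, which keeps large primes out of the denominators. Here we impose no such
zeros, and the starting point of the summation depends on $d$. Large primes do
then occur, but only in a part of the matrix which has small rank. The steps are
as follows.\\

\noindent $\bullet$ By Lemma 1, $S_n(R)$ is a linear form in $1$ and odd zeta
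values, of which any $|\cD|-1$ can be eliminated.\\

\noindent $\bullet$ Lemma 2 provides a non-zero Hankel determinant of almost
maximal size. Its proof adapts an argument of [FLSZ, \S5].\\

\noindent $\bullet$ Lemma 3 bounds the denominator of this determinant. The idea
of exploiting ranks prime by prime comes from [Fa]; see also [La] and [Da].\\

\noindent $\bullet$ The size of the determinant is governed by a logarithmic
energy with an upper constraint on the density, as in the work of Rakhmanov [Ra]
and Dragnev--Saff [DS] on discrete orthogonal polynomials. Lemma 4 bounds this
energy in closed form, and Lemma 5 applies the bound.\\

\noindent $\bullet$ Lemma 6 compares the two estimates. Each theorem is then
reduced to inequalities between explicit constants.

\section{Auxiliary results}

Throughout, $\cD$ is one of the sets $\{1,2\}$, $\{1,2,3,4\}$, $\{1,2,3,4,6\}$,
and $Z=\sum_{d\in\cD}\varphi(d)$, which equals $2$, $6$, $8$ respectively. We put
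$$
T_1=\tfrac32,\qquad T_2=T_3=1,\qquad T_4=\tfrac56,\qquad T_6=\tfrac23,
$$
so that $T_d\ge 1-2/d$. Write $d(\xi)$ for the denominator of a rational number
$\xi$, and let
$$
\cX=\{\xi\in\Q:\ d(\xi)\in\cD\}\subset\tfrac1{12}\Z,\qquad
\cS=\{\xi\in\cX:\ \xi>T_{d(\xi)}\,n\}.
$$
The integer $n$ is always sufficiently large, and implied constants do not depend
on it.

Fix an integer $h\ge 2Z-1$ and a subset $J$ of $\{3,5,\ldots,2h-1\}$ with
$|J|<|\cD|$. We work under the following hypothesis:
\begin{itemize}
\item[(H)] the numbers $\zeta(l)$, $l\in\{3,5,\ldots,2h-1\}\setminus J$, belong to
a number field $K\subset\mathbb{R}$ of degree $\delta$.
\end{itemize}
Since $|J|<|\cD|$, there are integers $w_d$ ($d\in\cD$), not all zero, such that
$\omega_l=\sum_{d\in\cD}w_dd^{\,l}$ vanishes for $l\in J$. After multiplying them
by a suitable integer, $\omega_l\zeta(l)$ is an algebraic integer of $K$ for every
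$l\in\{3,5,\ldots,2h-1\}$. For $\xi\in\cX$, put
$$
\chi(\xi)=\sum_{d\in\cD,\ d\xi\in\Z}w_d .
$$
This depends only on $d(\xi)$, so $\chi$ is even and $1$-periodic. It is non-zero
at $1/d$ if $d$ is the largest index with $w_d\ne0$. The series of the
introduction is
$$
S_n(R)=\sum_{\xi\in\cS}\chi(\xi)R(\xi).
$$

\begin{lem}
Let $R=\sum_{0<|k|\le n}R_k$, where $R_k(t)=\sum_{l=1}^{2h}c_{l,k}(t-k)^{-l}$ has
rational coefficients. Suppose that $R$ is odd and $R(t)=O(t^{-3})$ at infinity.
Then, with $B_l=\sum_kc_{l,k}$,
\begin{equation}
S_n(R)=\sum_{\substack{3\le l<2h\\ l\ \mathrm{odd}}}B_l\,\omega_l\zeta(l)
+\sum_{0<|k|\le n}\ \sum_{\substack{\xi\in\cX\\ \xi\ne k}}
\chi(\xi)\big(\un_{\xi\in\cS}-\un_{\xi>k}\big)R_k(\xi).
\end{equation}
Only the points with $|\xi|\le 3n/2$ contribute to the last sum. In particular,
$S_n(R)\in K$.
\end{lem}

\noindent \textbf{Proof}\\
The two indicators agree if $|\xi|>3n/2$. By periodicity of $\chi$, the difference
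between $S_n(R)$ and the double sum in (1) is the limit, as $X\to+\infty$, of
$$
\sum_k\sum_{k<\xi\le X}\chi(\xi)R_k(\xi)
=\sum_{l=1}^{2h}B_l\sum_{0<\xi\le X}\frac{\chi(\xi)}{\xi^l}+o(1).
$$
The decay of $R$ gives $B_1=0$, and its parity gives $B_l=0$ for even $l$. For
$l\ge3$ we have $\sum_{\xi>0}\chi(\xi)\xi^{-l}=\omega_l\zeta(l)$.\hfill$\square$\\

Let $N=hn$ and $D(x)=\prod_{k=1}^n(x-k^2)$. For a polynomial $P$ of degree
$\le 2N-2$, and for $0\le m\le N$, put
$$
\cL(P)=S_n\Big(\frac{t\,P(t^2)}{D(t^2)^{2h}}\Big),\qquad
\Delta_m=\det\big(\cL(x^{i+j})\big)_{0\le i,j<m},
$$
with $\Delta_0=1$. These series converge absolutely. From now on, $m$ denotes the
largest integer $\le N-1$ such that $\Delta_m\ne0$.

\begin{lem}
We have $1\le N-m\le 2h+Z+1$.
\end{lem}

\noindent \textbf{Proof}\\
As $\Delta_m\ne0$, there is a monic polynomial $Q$ of degree $m$ with
$\cL(x^jQ)=0$ for $j<m$. In fact
\begin{equation}
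\cL(x^jQ)=0\qquad(0\le j\le N-2).
\end{equation}
Otherwise let $j\ge m$ be the first exception. In the basis
$1,\ldots,x^{m-1}$, $Q,\ldots,x^{j-m}Q$, the form $\cL(P_1P_2)$ has two diagonal
blocks. The first has determinant $\Delta_m$. The second is anti-triangular, with
$\cL(x^jQ)$ on its antidiagonal. So $\Delta_{j+1}\ne0$, contrary to the choice
of $m$.

Let $V(t)=D(t^2)^{-2h}$. For $\xi\in\cX$, put $a(\xi)=\sgn(\xi)\chi(\xi)V(\xi)$ if
$|\xi|\in\cS$, and $a(\xi)=0$ otherwise. Consider the meromorphic function
$$
\Phi(t)=\sum_{\xi\in\cX}\frac{a(\xi)}{t-\xi}
=\sum_{\xi\in\cS}\frac{2\xi\,a(\xi)}{t^2-\xi^2}.
$$
There are $2Z$ points $\xi\in\cX$ such that exactly one of $|\xi|$, $|\xi+1|$
belongs to $\cS$. Let $\Pi$ be the monic polynomial with these roots, and put
$$
A(t)=\big(t(t+n+1)\big)^{2h}\Pi(t),\qquad B(t)=\big((t+1)(t-n)\big)^{2h}\Pi(t).
$$
Then $A(t)V(t+1)=B(t)V(t)$, and $A(\xi)a(\xi+1)=B(\xi)a(\xi)$ for every
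$\xi\in\cX$. Consequently
$$
A(t)\Phi(t+1)-B(t)\Phi(t)=\sum_{\xi\in\cX}\Big(a(\xi+1)\frac{A(t)-A(\xi)}{t-\xi}
-a(\xi)\frac{B(t)-B(\xi)}{t-\xi}\Big)
$$
is a polynomial. By (2), $Q(t^2)\Phi(t)$ differs by a polynomial from
$$
\Psi(t)=\sum_{\xi\in\cS}\frac{2\xi\,a(\xi)Q(\xi^2)}{t^2-\xi^2}
=t^{2-2N}\sum_{\xi\in\cS}\frac{2\xi^{2N-1}a(\xi)Q(\xi^2)}{t^2-\xi^2},
$$
and $\Psi(t)=O(|t|^{2-2N})$ as $t\to\infty$ on a vertical line, $n$ being fixed.
Therefore
$$
A(t)\,Q(t^2)\,\Psi(t+1)-B(t)\,Q((t+1)^2)\,\Psi(t)
$$
is a polynomial which is $O(|t|^{4h+2Z+2m+2-2N})$ on the imaginary axis.

If $N-m>2h+Z+1$, this polynomial is zero, and so $\Psi(t)/(Q(t^2)V(t))$ is
$1$-periodic. Choose $\xi$ with $\chi(\xi)\ne0$. For large integers $j$, this
periodic function has residue $\chi(\xi)$ at $\xi+j$ and residue $-\chi(\xi)$ at
$\xi-j$, a contradiction.\hfill$\square$\\

To normalize $\Delta_m$ we pass to partial fractions. For $1\le j\le h$ and
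$1\le k\le n$, let
$$
f^{\pm}_{j,k}(t)=\frac1{(t-k)^j}\pm\frac1{(-t-k)^j}.
$$
The functions $D(t^2)^hf^+_{j,k}(t)$ and $t^{-1}D(t^2)^hf^-_{j,k}(t)$ are
polynomials in $x=t^2$ of degree $<N$. Their coefficients are integers of size
$e^{O(n\log n)}$, and they form the rows of two $N\times N$ matrices $U^+$ and
$U^-$.

As a function of $x$, $f^+_{j,k}$ equals $(2k)^j(x-k^2)^{-j}$ plus terms with a
pole of lower order at $k^2$. The same holds for $t^{-1}f^-_{j,k}$, with leading
coefficient $(2k)^j/k$. By the confluent Vandermonde formula, the polynomials
$D(x)^h(x-k^2)^{-j}$ have determinant $\pm\prod_{k<k'}(k'^2-k^2)^{h^2}$ in the
monomial basis. Hence $U^\pm$ are invertible and
\begin{equation}
\log|\det U^+\det U^-|=h^2\sum_{\substack{1\le k,k'\le n\\ k\ne k'}}
\log|k^2-k'^2|+O(n\log n).
\end{equation}
We shall study the non-zero element of $K$
$$
\Omega_n=\det U^+\cdot\det U^-\cdot\Delta_m .
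$$

For $0\le y\le1$ and $x>1+y$, let $\rho(x,y)$ be the number of pairs
$(\theta,\pm)$ such that
\begin{equation}
\theta\in\cX,\qquad\theta>0,\qquad\theta x\le T_{d(\theta)}\pm y .
\end{equation}
If $\theta>1$, then $\theta\ge T_{d(\theta)}$ and (4) fails. So
$\rho\le2Z\le h+1$. Also $\rho=0$ for $x>10$. Define
$$
C=\frac32\,h(h+1)+\int_0^1\!\!\int_{1+y}^{\infty}\rho\,(2h+1-\rho)\dd x\dd y .
$$

\begin{lem}
There is a positive integer $M_n\le e^{Cn^2+o(n^2)}$ such that $M_n\Omega_n$ is an
algebraic integer. Moreover, every conjugate of $\Omega_n$ has modulus at most
$e^{O(n\log n)}$.
\end{lem}

\noindent \textbf{Proof}\\
Consider the $N\times N$ matrix
$$
G=\big(S_n(f^+_{j,k}f^-_{j',k'})\big)
=U^+\cdot\big(\cL(x^{i+i'})\big)_{0\le i,i'<N}\cdot{}^tU^- .
$$
By Jacobi's identity, a minor of order $m$ of $(U^\pm)^{-1}$, multiplied by
$\det U^\pm$, is up to sign a minor of order $N-m=O(1)$ of $U^\pm$. The
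Cauchy--Binet formula therefore writes $\Omega_n$ as a linear combination of the
$n^{O(1)}$ minors of order $m$ of $G$, with integer coefficients of size
$e^{O(n\log n)}$.

A product $f^+_{j,k}f^-_{j',k'}$ has at most four poles and bounded partial
fraction coefficients. By (1), the conjugates of the entries of $G$ are $O(n)$.
This gives the second assertion. For the first, we fix a prime $p$ and a
valuation $v$ of $K$ with $v(p)=1$, and we bound the valuation of any minor of
$G$. ``Integral'' will mean of valuation $\ge0$.\\

\noindent\textit{Scaling.} Call a pole $k$, $0<|k|\le n$, \textit{isolated} if
$n+|k|<p$. It is then congruent modulo $p$ to no other pole. Put $q_k=1$ if $k$ is
isolated. Otherwise let $q_k$ be the largest power of $p$ not exceeding $30n$. In
both cases $q_k/(k-k')$ is integral for every pole $k'\ne k$. The functions
$u_k=q_k/(t-k)$ satisfy
$$
u_ku_{k'}=\frac{q_{k'}}{k-k'}\,u_k-\frac{q_k}{k-k'}\,u_{k'} .
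$$
So the integral linear combinations of the $u_k^l$, $l\ge1$, are closed under
multiplication.

Replace each $f^\pm_{j,k}$ by $\tilde f^\pm_{j,k}=q_k^jf^\pm_{j,k}$, and call the
new matrix $\tilde G$. The valuation of a minor increases by at most
$h(h+1)\sum_{k=1}^nv(q_k)$. An entry of $\tilde G$ is $S_n(R)$, where
$R=\tilde f^+_{j,k}\tilde f^-_{j',k'}$ is an integral combination of powers of the
functions $u_{\pm k}$, $u_{\pm k'}$.\\

\noindent\textit{The non-integral terms.} Apply (1) to such an $R$. The first sum
is integral. In the second, $12(\xi-k)$ is a non-zero integer of modulus
$\le30n$. Hence $R_k(\xi)$ is integral unless $k$ is isolated and $v(\xi-k)>0$.

In this remaining case $p>n$, so $v(\xi-k)=1$ and $\xi=k+\theta p$ with
$\theta\in\cX$ and $d(\theta)=d(\xi)$. For every other pole $k'$, the number
$\xi-k'$ is a unit. Therefore $R(\xi)-R_k(\xi)$ is integral, and we may replace
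$R_k(\xi)$ by $R(\xi)$.

Now group the terms $(k,\xi)$ and $(-k,-\xi)$, where $k>0$. As $R$ is odd, they
contribute
$$
\chi(\xi)\big(\un_{\xi\in\cS}-\un_{-\xi\in\cS}-\sgn(\xi-k)\big)R(\xi).
$$
This vanishes if $-\xi\in\cS$. It also vanishes if $\xi\in\cS$, because then
$\xi>k$: indeed, $\xi<k$ would give, with $d=d(\xi)$,
$$
\xi\le k-\frac pd<k-\frac{k+n}d\le\Big(1-\frac2d\Big)n\le T_d\,n .
$$
For each isolated $k>0$ there remains only the set $W_k$ of the points
$\xi=k+\theta p$ with $\theta\in\cX\setminus\{0\}$ and $|\xi|\le T_{d(\theta)}n$.
By (4), it has at most $\rho_k=\rho(p/n,k/n)$ elements. We have proved that
$$
\tilde G=G_0+F^+\,\Lambda\;{}^tF^-,
$$
where $G_0$ is integral, $\Lambda$ is diagonal with integer entries, and $F^\pm$ is
the matrix of the values $\tilde f^\pm_{j,k}(\xi)$ at the points of all the
sets $W_{k'}$.\\

\noindent\textit{The minors.} For $\xi\in W_{k'}$, the value
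$\tilde f^\pm_{j,k}(\xi)$ is integral if $k\ne k'$, and has valuation $\ge-j$ if
$k=k'$. A term in the expansion of a minor of $F^\pm$ uses each point and each
pair $(j,k)$ at most once. As $\rho_k\le h+1$, its valuation is at least
$$
-\sum_k\big(h+(h-1)+\cdots+(h-\rho_k+1)\big)=-\frac12\sum_k\rho_k(2h+1-\rho_k).
$$
By the Laplace and Cauchy--Binet formulas, a minor of $\tilde G$ is an integral
combination of products of a minor of $F^+$ and a minor of $F^-$ (possibly of
order $0$). So every minor of $G$ has valuation $\ge-\nu_p$, where
$$
\nu_p=h(h+1)\sum_{k=1}^nv(q_k)
+\sum_{\substack{1\le k\le n\\ n+k<p}}\rho_k(2h+1-\rho_k).
$$

\noindent\textit{The sum over $p$.} Take $M_n=\prod_pp^{\nu_p}$, and compute
$\log M_n$ by summing first over $p$ for fixed $k$. By the prime number theorem,
$\sum_p\log q_k=n+k+o(n)$, since the primes with $p^2\le30n$ contribute only
$O(\sqrt n\log n)$. Next, $x\mapsto\rho(x,k/n)$ is a step function with a bounded
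number of jumps, so
$$
\sum_{p>n+k}\rho_k(2h+1-\rho_k)\log p
=n\int_{1+k/n}^\infty\big(\rho\,(2h+1-\rho)\big)(x,k/n)\dd x+o(n).
$$
Both estimates are uniform in $k$, and the last integral is a continuous function
of $k/n$. Summing over $k$ gives $\log M_n=Cn^2+o(n^2)$.\hfill$\square$

\section{Proof of Theorems 1 and 2}

We estimate $\Omega_n$ by means of logarithmic energy, and we first recall the
property that we need. For signed measures on $[0,+\infty[$, put
$$
I(\lambda,\lambda')=\iint\log|y^2-y'^2|\dd\lambda(y)\dd\lambda'(y'),\qquad
I(\lambda)=I(\lambda,\lambda).
$$
Suppose that $\lambda$ is finite and has total mass $0$, and that $I(\lambda)$ and
$\int\log(1+y)\dd\lambda$ converge absolutely. Then
\begin{equation}
I(\lambda)\le0 .
\end{equation}
For the kernel $\log|u-u'|$ and measures of compact support, this is
[ST, Lemma I.1.8]. The substitution $u=1/(1+y^2)$ reduces (5) to that case,
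because it does not change the energy of a measure of mass $0$.

Let $\mu$ be Lebesgue measure on $[0,1]$. The density of $\cS$ near $ny$ is
$$
z(y)=\sum_{d\in\cD,\ T_d<y}\varphi(d).
$$
For $\eta>0$ and $c\in\{\frac23,\frac56,1,\frac32\}$, put
$$
e_c=\eta\,\un_{c=1}+\sum_{d\in\cD,\ T_d=c}\varphi(d),\qquad
\kappa_\eta(r)=\sum_ce_c\arcsin\min\Big(1,\frac cr\Big)-\frac{\pi Z}2 .
$$
For $\alpha>3/2$, write $s_c=\sqrt{\alpha^2-c^2}$ and
\begin{multline*}
\Theta(c,c')=2cc'\log(s_c+s_{c'})-(c^2+c'^2)\log\frac{c's_c+cs_{c'}}{\alpha}\\
+\frac{(c-c')^2}2\log|c^2-c'^2| .
\end{multline*}
The last term is omitted if $c=c'$, so that $\Theta(c,c)=2c^2\log(\alpha/c)$.
Finally, summing over ordered pairs, let
$$
E(\eta,\alpha)=\sum_{c,c'}e_ce_{c'}\,\Theta(c,c').
$$

\begin{lem}
Suppose that $\kappa_\eta(\alpha)\ge0$. Let $\nu$ be a positive measure of compact
support and mass $\eta$, with density at most $z(y)$. Then
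$$
I(\eta\mu-\nu)\le-E(\eta,\alpha).
$$
\end{lem}

\noindent \textbf{Proof}\\
Let $\tau$ be the signed measure on $[0,\alpha]$ with density
$$
\eta\,\un_{y\le1}-z(y)=\sum_ce_c\un_{y\le c}-Z .
$$
Put $\lambda=\eta\mu-\nu$ and $\kappa=\kappa_\eta$. Then $\lambda\ge\tau$ on
$[0,\alpha]$, and
$$
\int_0^r\frac{\textup{d}\tau(y)}{\sqrt{r^2-y^2}}=\kappa(r)\qquad(0<r\le\alpha).
$$
The function $\kappa$ is non-increasing, hence non-negative on $]0,\alpha]$.

We sweep $\tau$ onto $[\alpha,+\infty[$. For $y'<\alpha$, put
$s'=\sqrt{\alpha^2-y'^2}$, and let $\beta_{y'}$ be the image under
$u\mapsto\sqrt{\alpha^2+u^2}$ of the probability measure
$s'\,\textup{d}u/(\pi(u^2+s'^2))$ on $\mathbb{R}$. If $s^2=\alpha^2-y^2$ and
$\textup{Re}(s)\ge0$, Poisson's formula for a half-plane gives
$$
\int\log|y^2-t^2|\dd\beta_{y'}(t)=2\log|s+s'| .
$$
For $y\ge\alpha$ this equals $\log|y^2-y'^2|$. For $y<\alpha$ it exceeds
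$\log|y^2-y'^2|$ by
$$
\log\frac{s+s'}{|s-s'|}
=\int_{\max(y,y')}^\alpha\frac{2r\dd r}{\sqrt{(r^2-y^2)(r^2-y'^2)}} .
$$
The measure $\lambda^*=\tau-\int\beta_{y'}\dd\tau(y')$ has mass $0$. Its density is
$O((y-\alpha)^{-1/2})$ to the right of $\alpha$ and $O(y^{-2})$ at infinity, so all
the energies below converge absolutely. By the preceding formulas, its potential
$g(y)=-\int\log|y^2-t^2|\dd\lambda^*(t)$ vanishes for $y\ge\alpha$, while
$$
g(y)=\int_y^\alpha\frac{2r\,\kappa(r)}{\sqrt{r^2-y^2}}\dd r\ge0\qquad(y<\alpha).
$$
Applying (5) to $\lambda-\lambda^*$, we obtain
\begin{align*}
-I(\lambda)&\ge-2I(\lambda,\lambda^*)+I(\lambda^*)
=2\int g\dd\lambda-\int g\dd\tau\\
&\ge\int g\dd\tau=\int_0^\alpha2r\,\kappa(r)^2\dd r .
\end{align*}

We have $\kappa'(r)=-\sum_{c<r}e_c\,c/(r\sqrt{r^2-c^2})$. Two integrations by parts
turn the last integral into
$$
\alpha^2\kappa(\alpha)^2+2\kappa(\alpha)\sum_ce_c\,c\,s_c
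+\sum_{c,c'}e_ce_{c'}\int_{\max(c,c')}^\alpha
\frac{cc'\,(2r^2-c^2-c'^2)}{r\sqrt{(r^2-c^2)(r^2-c'^2)}}\dd r .
$$
The first two terms are non-negative. The remaining integral equals
$\Theta(c,c')$, since both have the same derivative in $\alpha$ and vanish at
$\alpha=\max(c,c')$.\hfill$\square$

\begin{lem}
If $\alpha>3/2$ and $\kappa_h(\alpha)>0$, then
$$
\log|\Omega_n|\le-E(h,\alpha)\,n^2+O(n\log n).
$$
\end{lem}

\noindent \textbf{Proof}\\
The Cauchy--Binet formula gives Heine's expansion
$$
\Delta_m=\sum_{\substack{\xi_1<\cdots<\xi_m\\ \xi_i\in\cS}}\
\prod_{i=1}^m\frac{\chi(\xi_i)\,\xi_i}{D(\xi_i^2)^{2h}}\
\prod_{i\ne j}|\xi_i^2-\xi_j^2| .
$$
Fix one term of this sum; the estimates that follow are uniform in that term. Put
$y_i=\xi_i/n$, and let $\nu$ be the sum of the Lebesgue measures on the intervals
$[y_i,y_i+1/n]$. Its mass is $\eta=m/n=h+O(1/n)$. Intervals coming from the same
class modulo $\Z$ do not overlap, so the density of $\nu$ is at most $z(y)$.

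We have $|\xi_i-\xi_j|\ge|i-j|/12$. For $i\ne j$, the mean of $\log|u^2-u'^2|$ over
$[\xi_i,\xi_i+1]\times[\xi_j,\xi_j+1]$ is therefore at least
$\log|\xi_i^2-\xi_j^2|-O(1/|i-j|)$. For $i=j$ this mean is positive. Hence
\begin{equation}
\sum_{i\ne j}\log|\xi_i^2-\xi_j^2|\le2m^2\log n+n^2I(\nu)+O(n\log n).
\end{equation}

Let $H(y)=\int_0^1\log|y^2-t^2|\dd t$. A point $\xi\in\cS$ is at distance $\ge1/6$
from $1,\ldots,n$, and $t\mapsto\log|\xi^2-t^2|$ is monotonic on each side of
$\xi$. Comparing sum and integral gives
$$
\log|D(\xi^2)|=2n\log n+nH(\xi/n)+O(\log n),
$$
the error being even $O(1)$ for $\xi\ge2n$. On an interval of length $1/n$ the
function $H$ varies by $O((\log n)/n)$, so $\sum_iH(y_i)=nI(\mu,\nu)+O(\log n)$.
Moreover $H(y)\ge2\log(1+y)-O(1)$. Writing $hn=m+(N-m)$ and using Lemma 2, we get
\begin{multline}
-2h\sum_i\log|D(\xi_i^2)|\le-4Nm\log n-2n^2\eta\,I(\mu,\nu)\\
-4\sum_i\log(1+y_i)+O(n\log n).
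\end{multline}
A similar comparison of sum and integral in (3) gives
\begin{equation}
\log|\det U^+\det U^-|=2N^2\log n+n^2\eta^2I(\mu)+O(n\log n).
\end{equation}

The displayed multiples of $\log n$ in (6), (7) and (8) add up to
$2(N-m)^2\log n$, and the energies add up to $n^2I(\eta\mu-\nu)$. For large $n$ we
have $\kappa_\eta(\alpha)>0$ and $E(\eta,\alpha)=E(h,\alpha)+O(1/n)$. By Lemma 4,
the contribution of our term to $|\Omega_n|$ is at most
$$
e^{-E(h,\alpha)n^2+O(n\log n)}\prod_{i=1}^m(1+y_i)^{-3}.
$$
As $\sum_{\xi\in\cS}(1+\xi/n)^{-3}=O(n)$, the sum of these products over all terms
is at most $e^{O(n\log n)}$.\hfill$\square$

\begin{lem}
Under hypothesis \textup{(H)}, we have $E(h,\alpha)\le\delta\,C$ for every
$\alpha>3/2$ such that $\kappa_h(\alpha)>0$.
\end{lem}

\noindent \textbf{Proof}\\
The norm of $M_n\Omega_n$ from $K$ to $\Q$ is a non-zero integer. By Lemmas 3
and 5, the logarithm of its modulus is at most
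$(\delta C-E(h,\alpha)+o(1))n^2$.\hfill$\square$\\

We now evaluate $C$. Use the coordinates $y\in[0,1]$ and $w=x-1-y>0$, and put
$a_\theta=T_{d(\theta)}/\theta-1$ and $b_\theta=1/\theta-1$. The two inequalities
(4) define the regions
$$
P_\theta^+:\ w\le a_\theta+b_\theta\,y,\qquad
P_\theta^-:\ w\le a_\theta-(b_\theta+2)\,y .
$$
Both are empty for $\theta=5/6$. For the other values of $\theta$, they are a
trapezium and a triangle with the following areas:
$$
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|ccccccc}
\theta&3/4&1&2/3&1/2&1/3&1/4&1/6\\ \hline
a_\theta&1/9&1/2&1/2&1&2&7/3&3\\
b_\theta&1/3&0&1/2&1&2&3&5\\
|P_\theta^+|&5/18&1/2&3/4&3/2&3&23/6&11/2\\
|P_\theta^-|&1/378&1/16&1/20&1/6&1/2&49/90&9/14
\end{array}
$$
Keep the regions with $d(\theta)\in\cD$. Then $\rho$ is the sum of their indicator
functions, and $\rho(2h+1-\rho)=2h\rho-2\binom\rho2$. Hence
$$
C=\tfrac32h(h+1)+2h\,\Sigma-2\,(\Sigma^{++}+\Sigma^{+-}+\Sigma^{--}),
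$$
where $\Sigma$ is the sum of the areas of the regions, and $\Sigma^{++}$,
$\Sigma^{+-}$, $\Sigma^{--}$ are the sums of the areas of the intersections of
unordered pairs of distinct regions with the indicated signs.

These intersections are easily described. The $P^+_\theta$ increase from left to
right in the table. For opposite signs,
$$
|P^+_\theta\cap P^-_{\theta'}|=|P^-_{\theta'}|
-\frac{\max(0,a_{\theta'}-a_\theta)^2}{2(b_\theta+b_{\theta'}+2)} .
$$
Finally $P^-_{3/4}\subset P^-_{2/3}\subset P^-_1\subset P^-_{1/2}$, the last
triangle lies in each of $P^-_{1/3}$, $P^-_{1/4}$, $P^-_{1/6}$, and
$$
|P^-_{1/3}\cap P^-_{1/4}|=\tfrac{22}{45},\qquad
|P^-_{1/3}\cap P^-_{1/6}|=\tfrac{10}{21},\qquad
|P^-_{1/4}\cap P^-_{1/6}|=\tfrac{67}{126}.
$$
This gives the following values, the decimals being correct to within $10^{-4}$:
$$
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|cccc}
\cD&\Sigma&\Sigma^{++}&\Sigma^{+-}&\Sigma^{--}\\ \hline
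\{1,2\}&107/48&1/2&5/12&1/16\\
\{1,2,3,4\}&11.1874&11.6389&5.3989&1.2229\\
\{1,2,3,4,6\}&17.3302&21.5&9.4653&2.5127
\end{array}
$$
In what follows, the values of $\Theta$ are truncated, so they are lower
bounds.\\

\noindent \textbf{Proof of Theorem 1}\\
Suppose that at most two of $\zeta(5),\zeta(7),\ldots,\zeta(25)$ are irrational.
Let $J$ consist of their indices together with $3$. Then (H) holds with
$\cD=\{1,2,3,4\}$, $h=13$ and $K=\Q$. The last table gives
$$
C<527.4 .
$$
Here $e_{5/6}=2$, $e_1=16$ and $e_{3/2}=1$. Take $\alpha=17/8$. Then
$$
\kappa_{13}(\alpha)=2\arcsin\tfrac{20}{51}+16\arcsin\tfrac8{17}
+\arcsin\tfrac{12}{17}-3\pi=0.0041\ldots>0,
$$
and the values of the symmetric function $\Theta$ are
$$
\begin{array}{c|ccc}
&5/6&1&3/2\\ \hline
5/6&1.3001&1.3676&1.2047\\
1&&1.5075&1.3776\\
3/2&&&1.5673
\end{array}
$$
Hence $E(13,\alpha)>529.1>C$, which contradicts Lemma 6.\hfill$\square$\\

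\noindent \textbf{Proof of Theorem 2}\\
\textit{i)} If the assertion is false, (H) holds in the same way with
$\cD=\{1,2,3,4,6\}$, $h=21$ and $K=\Q$. We have $C<1354$, and
$e_{2/3}=e_{5/6}=2$, $e_1=24$, $e_{3/2}=1$. For $\alpha=7/3$ we find
$\kappa_{21}(\alpha)=0.071\ldots>0$, and the values of $\Theta$ are
$$
\begin{array}{c|cccc}
&2/3&5/6&1&3/2\\ \hline
2/3&1.1135&1.2304&1.2828&1.1925\\
5/6&&1.4300&1.5236&1.4446\\
1&&&1.6945&1.6633\\
3/2&&&&1.9882
\end{array}
$$
So $E(21,\alpha)>1357.8>C$, contradicting Lemma 6.\\

\noindent\textit{ii)} If the assertion is false, (H) holds with $\cD=\{1,2\}$,
$h=11$, $J=\{3\}$ and $\delta\le2$. We have $C<245.1$, $e_1=12$ and $e_{3/2}=1$.
For $\alpha=13/3$ we find $\kappa_{11}(\alpha)=0.006\ldots>0$ and
$$
\Theta(1,1)>2.9326,\qquad\Theta(1,\tfrac32)>3.5279,\qquad
\Theta(\tfrac32,\tfrac32)>4.7739 .
$$
So $E(11,\alpha)>511.7>2C$, contradicting Lemma 6.\hfill$\square$\\

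\noindent \textbf{Remark}\\
Lemma 6 also contains the theorem of [Fa]. If $\zeta(5)$ were rational, (H) would
hold with $\cD=\{1,2\}$, $h=3$, $J=\{3\}$ and $K=\Q$. Here $C=353/12<29.42$,
$e_1=4$ and $e_{3/2}=1$. For $\alpha=1.89$ we have
$\kappa_3(\alpha)=0.005\ldots>0$ and
$$
E(3,\alpha)>16\times1.2731+8\times1.0128+1.0399>29.5>C .
$$

\vspace{0.4cm}
\centerline{\textbf{References}}
\vspace{0.3cm}

\noindent [Da] M. Davidson, \textit{The irrationality of $\zeta(5)$ and finite
windows of odd zeta values}, arXiv:2612.06858 (2026).\\

\noindent [DS] P. D. Dragnev and E. B. Saff, \textit{Constrained energy problems
with applications to orthogonal polynomials of a discrete variable}, J. Anal.
Math. \textbf{72}, 223--259 (1997).\\

\noindent [Fa] A. Fauzan, \textit{$\zeta(5)$ is irrational}, preprint,
doi:10.5281/zenodo.22826419 (2026).\\

\noindent [FLSZ] S. Fischler, L. Lai, J. Sprang and W. Zudilin, \textit{Many more
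odd zeta values are irrational}, arXiv:2611.16156 (2026).\\

\noindent [FSZ] S. Fischler, J. Sprang and W. Zudilin, \textit{Many odd zeta
values are irrational}, Compos. Math. \textbf{155}, 938--952 (2019).\\

\noindent [La] L. Lai, \textit{The linear independence of $1$, $\zeta(3)$, and
$\zeta(4)$}, arXiv:2610.06838 (2026).\\

\noindent [LY] L. Lai and P. Yu, \textit{A note on the number of irrational odd
zeta values}, Compos. Math. \textbf{156}, 1699--1717 (2020).\\

\noindent [LZ] L. Lai and L. Zhou, \textit{At least two of
$\zeta(5),\zeta(7),\ldots,\zeta(35)$ are irrational}, arXiv:2103.00904 (2021).\\

\noindent [Ra] E. A. Rakhmanov, \textit{Equilibrium measure and the distribution
of zeros of the extremal polynomials of a discrete variable}, Sb. Math.
\textbf{187}, 1213--1228 (1996).\\

\noindent [Ri] T. Rivoal, \textit{Irrationalit\'e d'au moins un des neuf nombres
$\zeta(5)$, $\zeta(7),\ldots,\zeta(21)$}, Acta Arith. \textbf{103}, 157--167
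(2002).\\

\noindent [Sp] J. Sprang, \textit{Infinitely many odd zeta values are irrational.
By elementary means}, arXiv:1802.09410 (2018).\\

\noindent [ST] E. B. Saff and V. Totik, \textit{Logarithmic potentials with
external fields}, Grundlehren Math. Wiss. \textbf{316}, Springer (1997).\\

\noindent [Zu1] W. Zudilin, \textit{One of the numbers $\zeta(5)$, $\zeta(7)$,
$\zeta(9)$, $\zeta(11)$ is irrational}, Russian Math. Surveys \textbf{56},
774--776 (2001).\\

\noindent [Zu2] W. Zudilin, \textit{One of the odd zeta values from $\zeta(5)$ to
$\zeta(25)$ is irrational. By elementary means}, SIGMA \textbf{14}, 028 (2018).

\end{document}
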